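\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Approximating transition polynomials]{Approximating the Transition Polynomial of a Ribbon Graph and the Planar Potts Model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the transition polynomial of a ribbon graph, or of any $4$-regular graph, can be approximated in randomized polynomial time when the weights are nonnegative and the circuit variable lies in $[1,2]$. The algorithm is the heat-bath chain, for which we obtain a polynomial spectral gap independent of the weights. This gives approximation schemes for the interlace and two-variable Bollob\'as--Riordan polynomials of ribbon graphs. It also shows that random-cluster dynamics mixes rapidly on all planar graphs for $1\le q\le 4$, and that the ferromagnetic $3$- and $4$-state Potts models can be approximated on planar graphs at every temperature.
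\end{abstract}

\maketitle

\section{Introduction}

Delta-matroids stand to ribbon graphs as matroids stand to abstract graphs \cite{CMNR}. Under this correspondence the Tutte polynomial gives way to the transition polynomial $Q_{(w,x,0)}(D;y)$ of Brijder and Hoogeboom \cite{BH}. Morse \cite{Morse} expanded this polynomial in terms of activities, and deduced expansions of the interlace and two-variable Bollob\'as--Riordan polynomials. Such expansions can have exponentially many terms, and exact evaluation is \#P-hard at almost every point even for plane graphs \cite{Vertigan}. One therefore wants to know where these polynomials can be \emph{approximated}. For plane graphs this includes the approximability of the ferromagnetic Potts model, a case left open in Goldberg and Jerrum's study of the planar Tutte polynomial \cite{GJplanar}.

The transition polynomial of a ribbon graph is a special case of Jaeger's transition polynomial of a $4$-regular graph $F$ \cite{Jae},\[
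J(F;p,y)=\sum_{\sigma}p(\sigma)\,y^{c(\sigma)} .
\]
Here $\sigma$ pairs up the four half-edges at each vertex, $p(\sigma)$ is a product of nonnegative local weights, and $c(\sigma)$ is the number of circuits produced (see Section~\ref{sec:prelim} for details). The heat-bath chain samples the terms of this sum by repeatedly resampling the pairing at a random vertex. Our main result is the following.

\begin{theorem*}
Let $F$ be a $4$-regular graph with $n$ vertices and arbitrary nonnegative transition weights, and let $1\le y\le2$. The heat-bath chain has spectral gap at least $1/(16n^3)$, and $J(F;p,y)$ has a fully polynomial randomized approximation scheme (FPRAS).
\end{theorem*}

As applications, we obtain approximation schemes for the interlace and Bollob\'as--Riordan polynomials of all ribbon graphs, orientable or not. For plane graphs, $y=\sqrt q$ gives the random-cluster model. We deduce that its heat-bath chain mixes in polynomial time on every planar graph for $1\le q\le4$, and that the Tutte polynomial $T(G;\xi,\eta)$ of a planar graph has an FPRAS whenever $\xi,\eta>1$ and $1\le(\xi-1)(\eta-1)\le4$. The same holds on every fixed surface.

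On arbitrary graphs, approximation schemes are known for $q=2$ \cite{JS} and $0<q<1$ \cite{ALOV}, and Guo and Jerrum proved rapid mixing for $q=2$ \cite{GuoJ}. For $q>2$ the problem is \#BIS-hard \cite{GJpotts}, so in the range $2<q\le4$ some restriction on the graph is to be expected. Polynomial mixing throughout this range appears to be new even for the critical square grid on the torus, where Gheissari and Lubetzky proved a quasi-polynomial bound for $1<q\le 4$ \cite{GLquasi} and a polynomial bound for $q=3$ \cite{GL}. For $q>4$ mixing on that graph is exponentially slow \cite{GL,DGHMT}, so the bounds $q\le4$ and $y\le2$ are best possible for these chains.

The proof reveals one vertex at a time, rebalances a signed measure after each step, and pays for the rebalancing with a quadratic potential. This scheme is modelled on the recent work on counting common bases of two matroids \cite{OAI}; see also \cite{CL}. At $y=2$ the polynomial $J$ is a six-vertex partition function \cite{CLL}, which is a weighted count of common bases, and we do not claim that approximability at that single value is new. For $1<y<2$ we know no such description. The new ingredient is a local inequality for circuits (Proposition~\ref{prop:local}), which takes the place of the log-concavity used in matroid counting \cite{ALOV,BrH}. We close with some open questions.

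\section{Preliminaries}\label{sec:prelim}

\subsection{Transition polynomials}
Graphs may have loops and multiple edges.

\begin{definition} (transition polynomial) \cite{Jae}
Let $F$ be a $4$-regular graph. A \emph{transition} at a vertex $v$ is one of the three partitions of its half-edges into two pairs. Each transition $t$ at $v$ has a weight $p_v(t)\ge0$. Rescaling, we assume that $\sum_tp_v(t)=1$. A \emph{state} $\sigma$ chooses a transition $\sigma_v$ at each vertex. It decomposes the edges into $c(\sigma)$ closed trails, called \emph{circuits}, and has weight $p(\sigma)=\prod_vp_v(\sigma_v)$. The \emph{transition polynomial} is $J(F;p,y)=\sum_\sigma p(\sigma)y^{c(\sigma)}$. The \emph{circuit measure} is $\mu(\sigma)=p(\sigma)y^{c(\sigma)}/J(F;p,y)$.
\end{definition}

Suppose that $\tau$ chooses a transition at every vertex other than $v$. It produces some number $k(\tau)$ of circuits avoiding $v$, together with two trails that pair up the half-edges at $v$ according to some transition $t_0$. If $(\tau,t)$ is the state obtained by choosing $t$ at $v$, then
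\begin{equation}\label{eq:count}
c(\tau,t)=\begin{cases}k(\tau)+2&\text{if }t=t_0,\\ k(\tau)+1&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Ribbon graphs and delta-matroids}
We use the standard terminology of \cite{EMM}. Let $G=(V,E)$ be a ribbon graph with no isolated vertices. For $A\subseteq E$, let $f(A)$, $\kappa(A)$ and $g(A)$ be the number of boundary components, the number of components, and the Euler genus of the spanning ribbon subgraph $(V,A)$. Then
\begin{equation}\label{eq:euler}
|V|-|A|+f(A)=2\kappa(A)-g(A),\qquad 0\le g(A)\le g(E).
\end{equation}

The medial graph of $G$ is $4$-regular and has a vertex for each $e\in E$. Two of the transitions at this vertex represent the choices $e\in A$ and $e\notin A$, in such a way that the state representing $A$ has $f(A)$ circuits. We give the third transition weight zero. If $G$ is connected and $D(G)$ is its delta-matroid, then the smallest feasible sets of the twist $D(G)*A$ have size $f(A)-1$ \cite{CMNR}. Thus, in the notation of \cite{Morse},
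\begin{equation}\label{eq:Q}
Q_{(w,x,0)}(D(G);y)=\sum_{A\subseteq E}w^{|E|-|A|}x^{|A|}y^{f(A)-1}.
\end{equation}
Up to the factor $(w+x)^{|E|}/y$, this is a transition polynomial of the medial graph.

\subsection{The heat-bath chain}
Let $\rho$ be a nonnegative measure on a product of $n$ finite sets, and let $\varphi$ be a real function on this product. For a coordinate $v$, put
\[
\cE^\rho_v(\varphi)=\sum_\tau\ \min_{a\in\mathbb R}\ \sum_t\rho(\tau,t)\bigl(\varphi(\tau,t)-a\bigr)^2,
\qquad \cE^\rho(\varphi)=\sum_v\cE_v^\rho(\varphi),
\]
where $t$ ranges over the values of $v$ and $\tau$ over the values of all other coordinates.

The \emph{heat-bath chain} of a probability measure $\mu$ chooses a uniformly random coordinate and resamples it from its conditional law. Its eigenvalues are nonnegative and its Dirichlet form is $\cE^\mu/n$. Hence the \emph{Poincar\'e inequality}
\begin{equation}\label{eq:poincare}
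\Var_\mu(\varphi)\le C\,\cE^\mu(\varphi)\quad\text{for all }\varphi
\end{equation}
gives spectral gap at least $1/(Cn)$. In that case the chain started at $\sigma_0$ is within total variation distance $\varepsilon$ of $\mu$ after $O(Cn\log(1/(\varepsilon\mu(\sigma_0))))$ steps \cite{LP}.

Both $\Var_\mu$ and $\cE^\mu$ are built from minima of sums that are monotone in $\mu$. So if $\mu$ satisfies \eqref{eq:poincare}, and $a\mu\le\mu'\le\lambda a\mu$ for some $a>0$, then $\mu'$ satisfies \eqref{eq:poincare} with constant $\lambda C$. We call this the \emph{comparison principle}.

An FPRAS estimates a quantity to relative error $\varepsilon$, with probability at least $3/4$, in time polynomial in $1/\varepsilon$ and the size of the input.

\section{Links and open networks}\label{sec:links}

In this section we extend the weight $y^{c(\sigma)}$ to graphs that are not unions of cycles, and prove the local inequality on which the rest of the paper depends. Throughout Sections~\ref{sec:links} and~\ref{sec:gap} we fix $1\le y\le2$ and put $\gamma=2-y$.

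\begin{definition} (links and evaluation)
Fix a finite set of \emph{nodes}. For nodes $a,b$, not necessarily distinct, introduce a commuting variable $[ab]=[ba]$, called a \emph{link}. We regard a monomial in the links as a multigraph on the whole node set. A component is \emph{unicyclic} if it has as many links as nodes. For a monomial $\Gamma$ with $k$ components, put $\ev(\Gamma)=y^k$ if every component is unicyclic, and $\ev(\Gamma)=0$ otherwise. Extend $\ev$ linearly to real polynomials in the links. A \emph{linear form} is a real linear combination of links.
\end{definition}

The evaluation of a graph depends only on the node set and the number of links of each component. This has two consequences. First, the effect of multiplying a graph by $[ab]$ depends only on the components $X\ni a$ and $Y\ni b$, so we may write $[XY]$ for such a link. Second, if $T$ and $T'$ are trees on the same set of nodes, then
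\begin{equation}\label{eq:tree}
\ev(T\Psi)=\ev(T'\Psi)\quad\text{for every polynomial }\Psi .
\end{equation}

For disjoint sets of nodes $X$ and $Y$, define linear functionals $\alpha_X$ and $\beta_{XY}$ on linear forms as follows. On a link with two, one or no ends in $X$, the functional $\alpha_X$ takes the value $y$, $1$ or $0$, respectively. The functional $\beta_{XY}$ is $1$ on links from $X$ to $Y$ and $0$ on all other links. Checking on links, we see that
\begin{equation}\label{eq:merge}
\alpha_{X\cup Y}=\alpha_X+\alpha_Y-\gamma\beta_{XY}.
\end{equation}

\begin{lemma}\label{lem:trees}
Let $h$ and $h'$ be linear forms.
\begin{enumerate}
\item If $\Gamma$ consists of $k$ unicyclic components and one tree $X$, then $\ev(\Gamma h)=y^k\alpha_X(h)$.
\item If $\Gamma$ consists of $k$ unicyclic components and two trees $X,Y$, then
\[
\ev(\Gamma hh')=y^k\bigl(\alpha_X(h)\alpha_Y(h')+\alpha_Y(h)\alpha_X(h')-\gamma\beta_{XY}(h)\beta_{XY}(h')\bigr).
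\]
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity we may assume that $h$ and $h'$ are links. In (1), the link must either close a cycle in $X$, giving $k+1$ unicyclic components, or attach $X$ to another component, giving $k$.

In (2), suppose first that one of the links, say $h'$, joins $X$ to $Y$. Then $\Gamma h'$ has the single tree $X\cup Y$, and the formula follows from (1) and \eqref{eq:merge}. Otherwise each link meets at most one tree. The evaluation then vanishes unless one link meets $X$ and the other meets $Y$, in which case each contributes the same factor as in (1).
\end{proof}

We will fix transitions one at a time, and will also need to cut a circuit open. The next definition allows both operations.

\begin{definition} (network)
A \emph{network} consists of a set of nodes, a family of disjoint four-element sets of nodes called \emph{free vertices}, a multiset of \emph{fixed links}, and transition weights $p_v$ at each free vertex $v$. In a \emph{closed} network, the nodes of free vertices have degree one in the fixed links and all other nodes have degree two. An \emph{open} network is the same, except that two \emph{terminal} nodes $o,o'$, which lie in no free vertex, have degree one.
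\end{definition}

A $4$-regular graph is a closed network whose nodes are the half-edges and whose fixed links are the edges. We identify a transition $t$ with the product of its two links. A state $\sigma$ of a network chooses a transition at each free vertex, and $\Gamma_\sigma$ denotes the product of these transitions and the fixed links. The graph $\Gamma_\sigma$ consists of $c(\sigma)$ cycles and, in an open network, a path from $o$ to $o'$, which we call the \emph{open path}. The definitions of $J$ and $\mu$, and equation \eqref{eq:count}, apply to every closed network.

Let $v$ be a free vertex of an open network. Fix a tree $T_v$ on its four nodes. For each transition $t$ at $v$, fix a link $d_t$ joining the two pairs of $t$. Then $t\,d_t$ is also a tree on these four nodes, so by \eqref{eq:tree} it can be replaced by $T_v$ in any evaluation. We will also use the linear form
\[
\Theta_v=[oo']+\tfrac12\Bigl(\sum_{a\in v}[aa]-[oo]-[o'o']\Bigr).
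\]

Now let $\tau$ choose a transition at every free vertex other than $v$. The resulting graph $\Gamma_\tau$ consists of $k=k(\tau)$ cycles and three paths, and is of one of two types.
\begin{itemize}
\item[(I)] A path $W$ joins the terminals, and two paths $X,Y$ pair up the nodes of $v$. In the presence of $\Gamma_\tau$, the form $\Theta_v$ acts as $[XX]+[YY]$.
\item[(II)] Paths $X$ and $Y$ join $o$ and $o'$ to two nodes of $v$, and a path $W$ joins the other two nodes of $v$. In the presence of $\Gamma_\tau$, the form $\Theta_v$ acts as $[XY]+[WW]$.
\end{itemize}
In both cases $\Theta_v$ acts as a sum of two links. Therefore, for any links $e$ and $e'$,
\begin{equation}\label{eq:positive}
0\le\ev(\Gamma_\tau\Theta_v\,ee')\le2y^{k+3}.
\end{equation}

To a linear form $h$ we associate the numbers
\[
m_t(\tau)=\ev(\Gamma_\tau\,t\,h),\qquad z(\tau)=\ev(\Gamma_\tau T_v),\qquad \pi(\tau)=-\ev(\Gamma_\tau\Theta_vh^2),
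\]
and we write $m(\tau)$ for the vector with entries $m_t(\tau)$. Let
\[
K_v=\Bigl\{(m,z,\pi)\in\mathbb R^3\times\mathbb R\times\mathbb R:\ z\ge0,\ \pi\ge0,\ 2\sum_tp_v(t)m_t^2\le z\pi\Bigr\}.
\]
By the triangle and Cauchy--Schwarz inequalities, $K_v$ is a convex cone. It is also closed under increasing $\pi$.

\begin{prop}\label{prop:local}
If $\sum_tp_v(t)m_t(\tau)=0$, then $(m(\tau),z(\tau),\pi(\tau))\in K_v$.
\end{prop}

\begin{proof}
We omit $\tau$ from the notation, and all functionals are evaluated at $h$.

Suppose that $\Gamma_\tau$ has type (I). For each $t$, the only tree of $\Gamma_\tau t$ is $W$, so $m_t$ is a positive multiple of $\alpha_W$. The hypothesis forces $\alpha_W=0$ and $m=0$. By Lemma~\ref{lem:trees},
\[
\pi=-\ev(\Gamma_\tau[XX]h^2)-\ev(\Gamma_\tau[YY]h^2)=y^{k+1}\gamma\,(\beta_{WY}^2+\beta_{WX}^2)\ge0 .
\]
Since $z\ge0$, we are done in this case.

Suppose that $\Gamma_\tau$ has type (II), and put $S=X\cup Y$. One transition $t_0$ joins $X$ to $Y$ and closes $W$ into a cycle. Each of the other two joins all three paths into one. By Lemma~\ref{lem:trees}(1),
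\[
m_{t_0}=y^{k+1}\alpha_S,\qquad m_t=m':=y^k\alpha_{S\cup W}\quad(t\ne t_0),\qquad z=y^{k+1}.
\]
By Lemma~\ref{lem:trees}(2), applied to $\Gamma_\tau[XY]$ and to $\Gamma_\tau[WW]$,
\[
-\pi/y^k=\bigl(2\alpha_S\alpha_W-\gamma\beta_{SW}^2\bigr)+y\bigl(2\alpha_X\alpha_Y-\gamma\beta_{XY}^2\bigr).
\]
Using \eqref{eq:merge} and $y+\gamma=2$, we rewrite the two summands as
\begin{align*}
2\alpha_S\alpha_W-\gamma\beta_{SW}^2&=2\alpha_S\alpha_{S\cup W}-y\alpha_S^2-\gamma(\alpha_S-\beta_{SW})^2,\\
y\bigl(2\alpha_X\alpha_Y-\gamma\beta_{XY}^2\bigr)&=\alpha_S^2-\tfrac y2(\alpha_X-\alpha_Y)^2-\tfrac\gamma2(\alpha_X+\alpha_Y-2\beta_{XY})^2 .
\end{align*}
Since $y\ge1$ and $\gamma\ge0$, their sum is at most $2\alpha_S\alpha_{S\cup W}$. Hence $z\pi\ge-2m_{t_0}m'$.

Finally, put $a=p_v(t_0)$. The hypothesis says that $am_{t_0}+(1-a)m'=0$. Multiplying by $m_{t_0}+m'$ gives
\[
\sum_tp_v(t)m_t^2=am_{t_0}^2+(1-a)m'^2=-m_{t_0}m'\le z\pi/2 .
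\]
As $z>0$, this also shows that $\pi\ge0$.
\end{proof}

\section{Spectral gap of the heat-bath chain}\label{sec:gap}

In this section we average Proposition~\ref{prop:local} over the other free vertices and use the result to prove a Poincar\'e inequality. Until Theorem~\ref{thm:gap}, all transition weights are assumed to be positive.

Let $\cN$ be an open network, and put $\rho(\sigma)=p(\sigma)y^{c(\sigma)}$. For a linear form $h$ and a function $\varphi$ on states, let
\[
L(h,\varphi)=\sum_\sigma p(\sigma)\ev(\Gamma_\sigma h)\,\varphi(\sigma).
\]
We call $h$ \emph{balanced} if $L(h,1)=0$. For a free vertex $v$, define
\[
\bigl(M_v(h),Z_v,\Pi_v(h)\bigr)=\sum_\tau p(\tau)\bigl(m(\tau),z(\tau),\pi(\tau)\bigr),
\]
where $\tau$ ranges over the choices of transitions at the other free vertices. The entries $M_{v,t}(h)$ of $M_v(h)$ satisfy $\sum_tp_v(t)M_{v,t}(h)=L(h,1)$. Since $z(\tau)=\ev(\Gamma_\tau\,t\,d_t)$, Lemma~\ref{lem:trees}(1) shows that
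\begin{equation}\label{eq:zbound}
0\le z(\tau)\le2y^{c(\tau,t)}\quad\text{for every }t,
\end{equation}
and that $Z_v>0$ if and only if the open path meets $v$ in some state.

A balanced form need not remain balanced when a transition is fixed. The next lemma restores the balance. For a transition $r$ at a free vertex $u$, let $\cN^r$ be the network in which the links of $r$ are fixed and $u$ is no longer free. A superscript $r$ marks quantities computed in $\cN^r$.

\begin{lemma}\label{lem:split}
Let $h$ be balanced, and let $u$ be a free vertex with $Z_u>0$. For each transition $r$ at $u$, put
\[
b_r=M_{u,r}(h)/Z_u,\qquad h_r=h-b_rd_r .
\]
Then $\sum_rp_u(r)b_r=0$, and $h_r$ is balanced in $\cN^r$. Moreover, for every free vertex $v\neq u$,
\[
\sum_rp_u(r)M_v^r(h_r)=M_v(h),\qquad \sum_rp_u(r)Z_v^r=Z_v,\qquad \sum_rp_u(r)\Pi_v^r(h_r)\le\Pi_v(h).
\]
\end{lemma}

\begin{proof}
We have $\sum_rp_u(r)b_r=L(h,1)/Z_u=0$ and $L^r(h_r,1)=M_{u,r}(h)-b_rZ_u=0$. The identity for $Z_v$ holds by definition.

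By \eqref{eq:tree}, $\ev(r\,d_r\Psi)$ is independent of $r$ for every polynomial $\Psi$. Hence
\[
\sum_rp_u(r)\,b_r\ev(r\,d_r\Psi)=0 .
\]
So when we substitute $h_r=h-b_rd_r$ into the sums for $M_v$ and $\Pi_v$, the terms linear in $b_r$ cancel. This proves the identity for $M_v$. It also gives
\[
\sum_rp_u(r)\Pi_v^r(h_r)=\Pi_v(h)+\sum_rp_u(r)\,b_r^2\,\Pi_v^r(d_r),
\]
and $\Pi_v^r(d_r)\le0$ by \eqref{eq:positive}.
\end{proof}

\begin{prop}\label{prop:cone}
If $h$ is balanced, then $(M_v(h),Z_v,\Pi_v(h))\in K_v$ for every free vertex $v$. In particular, $\Pi_v(h)\ge0$.
\end{prop}

\begin{proof}
We use induction on the number of free vertices. Suppose first that $Z_u>0$ for some free vertex $u\ne v$. By induction, each triple $(M_v^r(h_r),Z_v^r,\Pi_v^r(h_r))$ lies in $K_v$. The result follows from Lemma~\ref{lem:split}, because $K_v$ is convex and closed under increasing the last coordinate.

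Otherwise, the open path meets no free vertex other than $v$ in any state. This includes the case that $v$ is the only free vertex. We claim that $\sum_tp_v(t)m_t(\tau)=0$ for every $\tau$. The result then follows by summing Proposition~\ref{prop:local} over $\tau$.

If some $\Gamma_\tau$ has type (I), then its path $W$ consists of fixed links, and so is the same for all $\tau$. Every $m_t(\tau)$ is then a positive multiple of $\alpha_W(h)$, which must vanish because $h$ is balanced.

If some $\Gamma_\tau$ has type (II), then a suitable transition at $v$ puts $X$, $Y$ and $W$ all on the open path. So these three paths consist of fixed links and are the same for all $\tau$. Thus $m(\tau)=y^{k(\tau)}m^*$ for a vector $m^*$ independent of $\tau$, and $\sum_tp_v(t)m_t^*=0$ because $h$ is balanced. This proves the claim.
\end{proof}

We can now bound $L(h,\varphi)$ in terms of the changes in $\varphi$ at single vertices. Write $\Pi(h)=\sum_v\Pi_v(h)$.

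\begin{prop}\label{prop:transport}
If $h$ is balanced, then $L(h,\varphi)^2\le\Pi(h)\,\cE^\rho(\varphi)$ for every $\varphi$.
\end{prop}

\begin{proof}
We again use induction on the number of free vertices. If no free vertex $u$ has $Z_u>0$, then the open path $W$ is the same in every state, and $\ev(\Gamma_\sigma h)=y^{c(\sigma)}\alpha_W(h)$. Since $h$ is balanced, $\alpha_W(h)=0$ and $L(h,\varphi)=0$.

Otherwise, choose $u$ with $Z_u>0$ and apply Lemma~\ref{lem:split}. Let $\varphi_r$ be the restriction of $\varphi$ to states with transition $r$ at $u$. As $h=h_r+b_rd_r$, we have
\[
L(h,\varphi)=R+\sum_rp_u(r)L^r(h_r,\varphi_r),\qquad
R=\sum_\tau p(\tau)z(\tau)\sum_rp_u(r)\,b_r\,\varphi(\tau,r),
\]
where $\tau$ and $z(\tau)$ refer to the vertex $u$. Let $\bar\varphi(\tau)$ attain the minimum in the definition of $\cE_u^\rho(\varphi)$. Since $\sum_rp_u(r)b_r=0$, we may replace $\varphi(\tau,r)$ by $\varphi(\tau,r)-\bar\varphi(\tau)$ in $R$. Then
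\begin{align*}
R^2&\le\Bigl(Z_u\sum_rp_u(r)b_r^2\Bigr)\sum_{\tau,r}p(\tau)p_u(r)z(\tau)\bigl(\varphi(\tau,r)-\bar\varphi(\tau)\bigr)^2\\
&\le\frac{2\sum_rp_u(r)M_{u,r}(h)^2}{Z_u}\,\cE_u^\rho(\varphi)\\
&\le\Pi_u(h)\,\cE^\rho_u(\varphi),
\end{align*}
where the first inequality is Cauchy--Schwarz, the second follows from \eqref{eq:zbound}, and the third from Proposition~\ref{prop:cone}.

By induction, $|L^r(h_r,\varphi_r)|\le(\Pi^r(h_r)\,\cE^{\rho^r}(\varphi_r))^{1/2}$. A second application of Cauchy--Schwarz gives
\[
L(h,\varphi)^2\le\Bigl(\Pi_u(h)+\sum_rp_u(r)\Pi^r(h_r)\Bigr)\Bigl(\cE_u^\rho(\varphi)+\sum_rp_u(r)\cE^{\rho^r}(\varphi_r)\Bigr).
\]
The first factor is at most $\Pi(h)$ by Lemma~\ref{lem:split}, and the second equals $\cE^\rho(\varphi)$.
\end{proof}

We now return to a closed network with $n$ free vertices and circuit measure $\mu$. Fix a free vertex $u$, and let $\tau$ range over the choices of transitions at the other free vertices. Let $\mu_t$ be the law of $\tau$ under $\mu$, conditioned on the transition $t$ at $u$. We compare the three measures $\mu_t$ with the probability measure
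\[
\nu(\tau)\propto p(\tau)\,y^{k(\tau)},
\]
in which $k(\tau)$ counts only the cycles avoiding $u$.

\begin{lemma}\label{lem:onestep}
For each transition $t$ at $u$, we have $\nu\le2\mu_t$. Moreover, every function $\psi$ of $\tau$ satisfies
\[
\bigl(\E_\nu\psi-\E_{\mu_t}\psi\bigr)^2\le16(n-1)\,\cE^{\mu_t}(\psi).
\]
\end{lemma}

\begin{proof}
Label the nodes of $u$ so that $t=[12][34]$. Form an open network by fixing the link $[12]$ and making $3$ and $4$ the terminals. Its states are the choices $\tau$, and $\rho(\tau)=p(\tau)y^{c(\tau,t)-1}$. Put
\[
\Lambda=\sum_\tau\rho(\tau),\qquad\Lambda'=\sum_\tau p(\tau)y^{k(\tau)+1},
\]
so that $\rho=\Lambda\mu_t$. By \eqref{eq:count}, $c(\tau,t)-1$ is $k(\tau)$ or $k(\tau)+1$. Hence $\Lambda\le\Lambda'$ and $\nu\le y\mu_t\le2\mu_t$.

Let $\Gamma$ be the graph of the state $\tau$ in the open network. The link $e=[34]$ closes the open path, so $\ev(\Gamma e)=y^{c(\tau,t)}$. Consider next the link $e'=[23]$. If node $2$ lies on the open path, then $\Gamma$ has $k(\tau)$ cycles and $e'$ has both ends on the path. Otherwise $\Gamma$ has $k(\tau)+1$ cycles and $e'$ has one end on the path. In either case $\ev(\Gamma e')=y^{k(\tau)+1}$. Therefore the linear form
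\[
h=\frac{e'}{\Lambda'}-\frac{e}{y\Lambda}
\]
satisfies $L(h,\psi)=\E_\nu\psi-\E_{\mu_t}\psi$. In particular, $h$ is balanced.

Let $v$ be one of the $n-1$ free vertices of the open network. Let $\tau'$ range over the choices of transitions at the other $n-2$, and let $k'(\tau')$ be the number of cycles of $\Gamma_{\tau'}$. Since $y\ge1$, we have $\sum_{\tau'}p(\tau')y^{k'(\tau')}\le\Lambda$. By \eqref{eq:positive}, the two squares in $h^2$ make nonpositive contributions to $\Pi_v(h)$, and the cross term gives
\[
\Pi_v(h)\le\frac{2}{y\Lambda\Lambda'}\sum_{\tau'}p(\tau')\,2y^{k'(\tau')+3}\le\frac{4y^2}{\Lambda'}\le\frac{16}{\Lambda}.
\]
The result now follows from Proposition~\ref{prop:transport}, because $\cE^\rho=\Lambda\cE^{\mu_t}$.
\end{proof}

\begin{theorem}\label{thm:gap}
Let $1\le y\le2$, and let $\mu$ be the circuit measure of a closed network with $n\ge1$ free vertices and nonnegative transition weights. Then
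\[
\Var_\mu(\varphi)\le16n^2\,\cE^\mu(\varphi)
\]
for every $\varphi$. In particular, the heat-bath chain has spectral gap at least $1/(16n^3)$.
\end{theorem}

\begin{proof}
Both sides are continuous in the weights, so we may assume that the weights are positive. We use induction on $n$, noting that the inequality is trivial for $n=0$.

Fix a free vertex $u$. Let $s_t=\mu(\sigma_u=t)$ and $\varphi_t(\tau)=\varphi(\tau,t)$, and let $\bar\varphi(\tau)$ be the conditional mean of $\varphi$ given $\tau$. Then
\[
\sum_ts_t\,\E_{\mu_t}(\varphi_t-\bar\varphi)^2=\cE^\mu_u(\varphi),\qquad
\sum_ts_t\,\cE^{\mu_t}(\varphi_t)=\sum_{v\ne u}\cE_v^\mu(\varphi)=:\cE' .
\]
By Lemma~\ref{lem:onestep} and Jensen's inequality,
\begin{align*}
\bigl(\E_{\mu_t}\varphi_t-\E_\nu\bar\varphi\bigr)^2
&\le2\bigl(\E_{\mu_t}\varphi_t-\E_\nu\varphi_t\bigr)^2+2\,\E_\nu(\varphi_t-\bar\varphi)^2\\
&\le32(n-1)\,\cE^{\mu_t}(\varphi_t)+4\,\E_{\mu_t}(\varphi_t-\bar\varphi)^2 .
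\end{align*}
Each $\mu_t$ is the circuit measure of a closed network with $n-1$ free vertices. Hence
\begin{align*}
\Var_\mu(\varphi)&\le\sum_ts_t\Var_{\mu_t}(\varphi_t)+\sum_ts_t\bigl(\E_{\mu_t}\varphi_t-\E_\nu\bar\varphi\bigr)^2\\
&\le16(n-1)^2\cE'+32(n-1)\cE'+4\,\cE_u^\mu(\varphi)\\
&\le16n^2\,\cE^\mu(\varphi),
\end{align*}
where the first inequality follows from the law of total variance and the second uses the inductive hypothesis.
\end{proof}

\begin{cor}\label{cor:fpras}
There is an FPRAS for $J(F;p,y)$ that takes as input a $4$-regular graph or closed network $F$, nonnegative transition weights $p$, and a number $y\in[1,2]$.
\end{cor}

\begin{proof}
We use the standard reduction from counting to sampling \cite{JVV}. Let $\sigma^*$ choose a heaviest transition at each free vertex. By \eqref{eq:count}, whatever the other transitions are, a given vertex agrees with $\sigma^*$ with conditional probability at least $1/(3y)\ge1/6$. Thus $\mu(\sigma^*)$ is a product of $n$ conditional probabilities, each at least $1/6$.

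Each of these is a one-vertex marginal in a closed network obtained by fixing some transitions of $\sigma^*$. By Theorem~\ref{thm:gap}, the heat-bath chain of that network, started at the restriction of $\sigma^*$, gives a sample with total variation error $\delta$ in $O(n^3(n+\log(1/\delta)))$ steps. So we can estimate each factor to relative error $\varepsilon/(4n)$, with failure probability at most $1/(4n)$, in polynomial time. Finally, $J=p(\sigma^*)y^{c(\sigma^*)}/\mu(\sigma^*)$.
\end{proof}

Inputs are understood to be rational. The square roots that occur below cause no difficulty. The polynomials involved have nonnegative coefficients and polynomially bounded degree, so their arguments can be rounded to polynomially many digits while keeping $y\in[1,2]$.

\section{The Interlace, Bollob\'as--Riordan and Tutte Polynomials}

\subsection{The Interlace Polynomial}
The two-variable interlace polynomial of a delta-matroid is $\bar q(D;x,y)=Q_{(1,x,0)}(D;y)$ \cite{BH}. Equation \eqref{eq:Q} and Corollary~\ref{cor:fpras} immediately give the following.

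\begin{theorem}\label{thm:Q}
For $w,x>0$ and $1\le y\le2$, there is an FPRAS for $Q_{(w,x,0)}(D(G);y)$, and hence for $\bar q(D(G);x,y)$, over all connected ribbon graphs $G$.
\end{theorem}

The interlace polynomial has its origin in counting circuit partitions, and for that problem the restriction to degree four can be removed. The \emph{circuit partition polynomial} of an Eulerian graph is the sum of $y^{\#\text{circuits}}$ over all ways of pairing the half-edges at each vertex. For an Eulerian digraph, incoming half-edges must be paired with outgoing ones.

\begin{cor}
For $1\le y\le2$, the circuit partition polynomial has an FPRAS over all Eulerian graphs and digraphs.
\end{cor}

\begin{proof}
A free vertex placed on two parallel strands can swap them with any prescribed probability, and otherwise leave them alone. A uniformly random permutation of $k$ strands can be built from $\binom k2$ such vertices. For $i=1,\dots,k-1$ in turn, swap strands $i$ and $k$ with probability $1/(i+1)$. This places a uniformly random strand in position $k$. Then shuffle the first $k-1$ strands in the same way.

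In a digraph, use this shuffle to join the incoming half-edges at each vertex to the outgoing ones. In a graph, shuffle all half-edges at the vertex and then join them by a fixed perfect matching. In both cases the induced pairing is uniform and no circuit lies inside the shuffle. So the transition polynomial of the resulting closed network is the circuit partition polynomial divided by the number of circuit partitions, and Corollary~\ref{cor:fpras} applies.
\end{proof}

\subsection{The Bollob\'as--Riordan Polynomial}
Let $\tilde R$ be the two-variable Bollob\'as--Riordan polynomial. Let $r_{\min}$ and $r_{\max}$ be the least and greatest sizes of a feasible set of $D$. For $a,b>0$ we have
\[
\tilde R(D;a+1,b+1)=\sqrt{a^{r_{\max}}/b^{r_{\min}}}\;Q_{(1,\sqrt{b/a},0)}\bigl(D;\sqrt{ab}\bigr);
\]
see \cite[Section~5.2]{Morse}. For a connected ribbon graph, $r_{\min}=|V|-1$ and $r_{\max}=|E|-f(E)+1$ are easily computed. Theorem~\ref{thm:Q} therefore yields the following.

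\begin{theorem}
If $\xi,\eta>1$ and $1\le(\xi-1)(\eta-1)\le4$, then $\tilde R(D(G);\xi,\eta)$ has an FPRAS over all connected ribbon graphs $G$.
\end{theorem}

\subsection{The Tutte Polynomial}
For a graph $G=(V,E)$ with edge weights $\lambda_e>0$, the \emph{random-cluster partition function} is
\[
\mathcal Z(G;q,\lambda)=\sum_{A\subseteq E}q^{\kappa(A)}\prod_{e\in A}\lambda_e .
\]
The \emph{random-cluster measure} chooses $A$ with probability proportional to its term in this sum. For a positive integer $q$, the sum is the partition function of the ferromagnetic $q$-state Potts model. If $q=(\xi-1)(\eta-1)$ and every $\lambda_e$ equals $\eta-1$, then it is $(\xi-1)^{\kappa(E)}(\eta-1)^{|V|}\,T(G;\xi,\eta)$.

\begin{theorem}\label{thm:rc}
Let $G$ be a graph with $n\geq1$ edges that embeds in a surface of Euler genus $g$, and let $1\le q\le4$. For all positive edge weights, the heat-bath chain of the random-cluster measure has spectral gap at least $1/(16\,q^{g/2}n^3)$. For fixed $g$, the partition function $\mathcal Z(G;q,\lambda)$ has an FPRAS.
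\end{theorem}

\begin{proof}
Discard isolated vertices, and give $G$ the structure of a ribbon graph of Euler genus at most $g$. Put $y=\sqrt q$. By \eqref{eq:euler},
\[
q^{\kappa(A)}\prod_{e\in A}\lambda_e=y^{|V|+g(A)}\cdot y^{f(A)}\prod_{e\in A}(\lambda_e/y).
\]
The expression $y^{f(A)}\prod_{e\in A}(\lambda_e/y)$ is proportional to a circuit measure on the medial graph, and $1\le y^{g(A)}\le q^{g/2}$. The gap bound follows from Theorem~\ref{thm:gap} and the comparison principle.

For the FPRAS, let $A^*=\{e:\lambda_e\ge1\}$. Whatever the other edges do, a given edge agrees with $A^*$ with conditional probability at least $1/(1+q)\ge1/5$. Conditioning on an edge amounts to deleting or contracting it, which preserves embeddability. The proof of Corollary~\ref{cor:fpras} now applies with $A^*$ in place of $\sigma^*$.
\end{proof}

Together with the FPRAS of \cite{ALOV} for $0<q<1$, this gives our last result.

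\begin{cor}
For planar graphs, and for graphs on any fixed surface, $T(G;\xi,\eta)$ has an FPRAS whenever $\xi,\eta>1$ and $(\xi-1)(\eta-1)\le4$. On these graphs, the ferromagnetic $3$- and $4$-state Potts models have an FPRAS for arbitrary positive couplings.
\end{cor}

For every $q>4$, the heat-bath chain of the critical random-cluster model on the $\ell\times\ell$ toroidal grid has spectral gap $e^{-\Omega(\ell)}$ \cite{GL,DGHMT}. The comparison in the proof of Theorem~\ref{thm:rc} transfers this bound to the medial graph, with $y=\sqrt q$. Hence no polynomial bound on the gap holds in Theorem~\ref{thm:rc} for any $q>4$, or in Theorem~\ref{thm:gap} for any $y>2$.

\section{Conclusion}

For $1\le y\le2$, the heat-bath chain approximates the transition polynomial of every ribbon graph in polynomial time, and $2$ is the exact upper limit for this chain. We have not shown that approximation itself is hard for $y>2$. We expect that it is NP-hard over all ribbon graphs. For planar graphs the answer may be different, since slow mixing of one chain does not exclude other algorithms.

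The exponent in Theorem~\ref{thm:gap} is probably not optimal. One factor of $n$ in the Poincar\'e constant comes from Lemma~\ref{lem:onestep} and the other from the induction, and it is not clear that both are needed.

Finally, although \eqref{eq:Q} depends only on the delta-matroid $D(G)$, our proof uses the circuits themselves through the evaluation of Section~\ref{sec:links}. It cannot extend to all matroids unless \#BIS has an FPRAS, by the hardness of the Potts model on general graphs \cite{GJpotts}. It would be interesting to find a delta-matroid form of Proposition~\ref{prop:local}, and with it the largest natural class of delta-matroids for which the transition polynomial can be approximated up to $y=2$.

\end{document}
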